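\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\popo}{\pr^1\times\pr^1}
\newcommand{\pnk}{\pr^{n_1}\times\cdots\times\pr^{n_k}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Multigraded regularity: general fat points of equal multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hilbert function and the multigraded regularity of $s$ general points of multiplicity $m$ in $\popo$, for every $m$ and every $s$ above an absolute constant. The same argument proves the Segre--Harbourne--Gimigliano--Hirschowitz conjecture for that many points of equal multiplicity in $\pr^2$. For arbitrary fat points in $\pnk$ we prove a multigraded Segre bound.
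\end{abstract}

\maketitle

\section*{Introduction}

Let $Z=m_1P_1+\cdots+m_sP_s$ be a scheme of fat points in a product of complex projective spaces. Its multigraded regularity $\reg_B(Z)$, in the sense of Maclagan and Smith \cite{MS}, consists of the multidegrees in which $Z$ imposes independent conditions. For points of $\popo$ in generic position, Sidman and Van Tuyl \cite[Theorem 5.1]{SVT} proved that
\begin{equation}\label{eq:svt}
a,b\ge \max_i m_i-1\ \text{ and }\ a+b\ge \sum_i m_i-1
\quad\Longrightarrow\quad (a,b)\in\reg_B(Z).
\end{equation}
If all multiplicities equal $m$, this asks for $a+b\ge sm-1$. Counting conditions suggests that general points should need little more than $(a+1)(b+1)\ge s\binom{m+1}{2}$.

The exact answer for general points is predicted by the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture. For equal multiplicities and arbitrary $s$ in $\popo$, the answer is known when $m\le 8$ \cite{D2} and when $\min\{a,b\}\le m$ \cite{CCO}. In $\pr^2$ it is known when $m\le42$ \cite{D1} and when $s$ is a square \cite{CM2,Ev,R}. Alexander and Hirschowitz \cite{AH} obtained it when $s$ is large compared with $m$, and Ro\'e \cite{R} showed that $s\ge4m^2$ is enough in the plane.

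Nagata's conjecture, an asymptotic consequence of SHGH, was recently proved in work released by OpenAI \cite{O1} (see also \cite{T}). There are versions on other surfaces, with a threshold for $s$ that depends on the polarization \cite{O2,B,I}. These results do not give the Hilbert function. In the plane, together with Kawamata--Viehweg vanishing, they leave about $\sqrt s/2$ possible values for the regularity.

Our main result (Theorem \ref{thm:main}) gives the exact value, with a threshold that does not depend on $m$ or on the bidegree. \emph{There is an absolute constant $s_0$ such that, for every $s\ge s_0$ and every $m$, a union $Z$ of $s$ general $m$-fold points of $\popo$ has Hilbert function}
\[
\HH_Z(a,b)=\min\Big\{(a+1)(b+1),\ s\binom{m+1}{2}\Big\}\qquad\text{\emph{for all }}a,b\ge2m .
\]
We also compute all the remaining values (Corollary \ref{cor:all}), so $\reg_B(Z)$ is completely determined. For instance, the least $a$ with $(a,a)\in\reg_B(Z)$ is $\lceil\sqrt{sm(m+1)/2}\,\rceil-1$, whereas \eqref{eq:svt} requires $a\ge(sm-1)/2$. The theorem also yields the SHGH conjecture for $s\ge s_0$ points of equal multiplicity in $\pr^2$ (Corollary \ref{cor:plane}). The constant $s_0$ is effective but large, and we have not computed it. We do not settle the conjecture for small $s$ or for unequal multiplicities.

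The paper is arranged as follows. In \S1 we fix notation and recall some specializations. In \S2 we allow arbitrary supports and multiplicities. Theorem \ref{thm:segre} extends \eqref{eq:svt} to every fat point scheme in $\pnk$; for $k=1$ it is the Segre bound of Nagel and Trok \cite{NT}.

The remaining sections are independent of \S2. In \S3 we prove an approximate interpolation theorem for monomial schemes. Its key ingredient, Lemma \ref{lem:triangle}, is a form of OpenAI's nodal cubic argument. The main new step is in \S4, where Proposition \ref{prop:absorb} turns approximate interpolation into exact interpolation by absorbing the error in the $m$th neighborhood of a curve. The two are combined in \S5.

\section{Setup}

\subsection{Regularity and Hilbert functions}
We work over $\C$. Write $\HH_Z$ for the multigraded Hilbert function of the coordinate ring of $Z$. We need only one fact about $\reg_B$.

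\begin{theorem}[Proposition 6.7 in \cite{MS}]
If $Z\subseteq\pnk$ is a scheme of fat points, then $\underline d\in\reg_B(Z)$ if and only if $\HH_Z(\underline d)=\deg Z$.
\end{theorem}

\subsection{Two ruled surfaces}
For a bounded set $\Delta\subset\mathbb R^2$, let $V(\Delta)$ be the span of the monomials $x^iy^j$ with $(i,j)\in\Delta\cap\Z^2$. Let $T(A,B)$ be the triangle with vertices $(0,0),(A,0),(0,B)$. For $e\in\{0,1\}$ put
\[
\Delta_e(a,b)=\{(i,j)\mid i\ge0,\ 0\le j\le b,\ i+ej\le a+eb\}.
\]
The associated toric surface $S_e$ is $\popo$ if $e=0$, and the blow-up of $\pr^2$ at a point if $e=1$. We write $(a,b)$ for the divisor class with space of sections $V(\Delta_e(a,b))$. Then
\[
(a,b)\cdot(a',b')=ab'+a'b+ebb',\qquad -K=(2-e,2).
\]
If $a,b\ge0$, the class $(a,b)$ is base point free, has no higher cohomology, and has $h^0=(a+1)(b+1)+e\binom{b+1}{2}$. Plane curves of degree $d$ form the class $(0,d)$ on $S_1$.

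\subsection{Specializations}
A finite scheme $Y$ \emph{kills} a finite dimensional space of functions $V$ if no nonzero element of $V$ vanishes on $Y$. This condition is open in flat families. More generally, the dimension of the subspace vanishing on $Y$ is upper semicontinuous.

If $V$ is a $w$-dimensional space of holomorphic functions on a disc, then its orders of vanishing are $0,\dots,w-1$ wherever its Wronskian is nonzero. So orders of vanishing with sum $t$, prescribed at general points, impose $\min\{t,w\}$ conditions. We call this the \emph{Wronskian argument}.

The next lemma is Dumnicki's cutting method \cite{D1}.

\begin{lemma}\label{lem:cut}
Let $A_1,A_2\subset\Z^2$ be finite sets strictly separated by a line. If $Y_i\subset(\C^*)^2$ kills $V(A_i)$ for $i=1,2$, then a disjoint union of torus translates of $Y_1$ and $Y_2$ kills $V(A_1\cup A_2)$.
\end{lemma}

\begin{proof}
Take a nonconstant affine function $\ell$ that is negative on $A_1$ and positive on $A_2$. For $\tau>0$, let $g$ be the torus element at which the monomial with exponent $\alpha$ takes the value $\tau^{\ell(\alpha)-\ell(0)}$. In the evaluation matrix on $gY_1\cup g^{-1}Y_2$, multiply column $\alpha$ by $\tau^{|\ell(\alpha)|}$. After rescaling the rows, the limit as $\tau\to0$ is block diagonal with injective blocks.
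\end{proof}

\begin{lemma}\label{lem:zoom}
Let $V$ be a finite dimensional space of convergent power series in $u,v$. Give $u,v$ weights $\alpha>0$ and $\beta\ge0$. If $\beta=0$, assume that the elements of $V$ are polynomials in $v$. Suppose that $Y\subset\C^2$ kills a space of polynomials containing the lowest weight form of every element of $V$. Then the image of $Y$ under $(u,v)\mapsto(\tau^\alpha u,\tau^\beta v)$ kills $V$ for all small $\tau>0$.
\end{lemma}

\begin{proof}
Choose a basis $F_i$ of $V$ whose lowest weight forms are linearly independent. Suitable multiples of the $F_i(\tau^\alpha u,\tau^\beta v)$ converge to these forms.
\end{proof}

\section{A bound for arbitrary fat points}

Let $\pi_l$ be the projection to $\pr^{n_l}$, and let $\langle\ \rangle$ denote linear span.

\begin{theorem}\label{thm:segre}
Let $Z=m_1P_1+\cdots+m_sP_s\subseteq\pnk$. Suppose that $d_l\ge\max_i m_i-1$ for all $l$, and that
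\begin{equation}\label{eq:segre}
\sum_{P_i\in X}m_i\le1+\sum_{l=1}^k d_l\dim\langle\pi_l(X)\rangle
\end{equation}
for every subset $X$ of the support with $|X|\ge2$. Then $\underline d\in\reg_B(Z)$.
\end{theorem}

As in \cite{NT}, we build products of linear forms by partitioning a matroid. We use two facts about a finite set $E$.
\begin{enumerate}
\item[$(i)$] Given matroids on $E$ with rank functions $r_j$, the set $E$ is a union of one independent set from each if and only if $|A|\le\sum_jr_j(A)$ for all $A\subseteq E$ \cite{EF}.
\item[$(ii)$] Let $f$ be integer valued, nondecreasing, submodular, and nonnegative on nonempty sets. The sets all of whose nonempty subsets $A$ satisfy $|A|\le f(A)$ form a matroid. The rank of $A$ is the minimum of $|A_0|+\sum_{t=1}^nf(A_t)$ over partitions $A=A_0\sqcup\cdots\sqcup A_n$ with $A_1,\dots,A_n$ nonempty \cite{Ed}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:segre}]
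Fix a point $P$ of the support. Put $T_l=\C^{n_l+1}/\pi_l(P)$, so that the cotangent space at $P$ is $T^*=\bigoplus T_l^*$. For a multiset $A$ of other points, $\rho_l(A)=\dim\langle\pi_l(A\cup\{P\})\rangle$ is the rank of its image in $T_l$.

\smallskip\noindent{\it Claim.} Let $c\ge0$, and let $d_l\ge c$ for all $l$. Let $E$ be a multiset of points other than $P$ such that $|A|+c\le\sum d_l\rho_l(A)$ for all nonempty $A\subseteq E$. Consider the forms of degree $\underline d$ that vanish on $E$ with its multiplicities and have order at least $c$ at $P$. Their terms of order $c$ at $P$ make up all of $\operatorname{Sym}^cT^*$.

\smallskip
By \eqref{eq:segre}, the claim applies to $P=P_i$, $E=Z-m_iP_i$ and each $c<m_i$. This gives the theorem.

We prove the claim by induction on $c$. If $c=0$, then $(i)$ partitions $E$ into sets, $d_l$ of which are independent in $T_l$ for each $l$. Such a set lies on a hyperplane of $\pr^{n_l}$ that misses $\pi_l(P)$, and we multiply the equations.

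Let $c\ge1$, and let $\phi$ be a nonzero functional on $\operatorname{Sym}^cT^*$. There are $l$, $g\in\operatorname{Sym}^{c-1}T^*$ and $0\ne\xi\in T_l$ with $\phi(\ell g)=\ell(\xi)$ for all $\ell\in T_l^*$. Put $f=\sum_id_i\rho_i-\rho_l-(c-1)$. This function satisfies the conditions of $(ii)$, and our hypothesis reads $|A|\le f(A)+\rho_l(A)-1$. For disjoint nonempty $A_1,\dots,A_n$ with union $A'$ and $n\ge1$, we assert that
\begin{equation}\label{eq:part}
|A'|\le\sum_tf(A_t)+\rho_l(A')-1 .
\end{equation}
Let $\delta=\sum\rho_l(A_t)-\rho_l(A')$. If $\delta\le n-1$, add the hypotheses for the $A_t$. Otherwise
\[
f(A')\le\sum f(A_t)-(d_l-1)\delta+(n-1)(c-1)\le\sum f(A_t),
\]
and we use the hypothesis for $A'$.

By \eqref{eq:part}, $(i)$ and $(ii)$, we can write $E=I\sqcup E'$, where $I$ is independent in $T_l/\xi$ and $E'$ is independent for $f$. Choose $\ell\in T_l^*$ vanishing on $I$ with $\ell(\xi)\ne0$. By induction there is a form $G$ of degree $\underline d-e_l$ that vanishes on $E'$ and has leading term $g$ at $P$. Then $\ell G$ vanishes on $E$, and $\phi(\ell g)\ne0$.
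\end{proof}

\begin{remark}
In $\popo$ this gives \eqref{eq:svt} whenever no two points share a coordinate. The inequality \eqref{eq:segre} is necessary whenever $X$ lies on a smooth rational curve of multidegree $(\dim\langle\pi_l(X)\rangle)_l$. In particular, \eqref{eq:svt} describes all of $\reg_B(Z)$ for points on the diagonal of $\popo$.
\end{remark}

\section{Monomial valuations and vanishing}

A \emph{type} is a pair of rational numbers $W\ge H>0$. Local coordinates $u,v$ at a point of a smooth surface define a valuation of type $(W,H)$ by
\[
\val\Big(\sum c_{ij}u^iv^j\Big)=\min\{i/W+j/H\mid c_{ij}\ne0\}.
\]
For any integer $\ell\ge W/H$, it depends only on the curvilinear scheme with ideal $(u^\ell,v)$. These schemes form an irreducible variety of dimension $\ell+1$, so we may speak of very general valuations of a given type.

\begin{definition}
A list of types $(W_i,H_i)$ \emph{fills} a convex polygon $\Delta$ if $\sum W_iH_i=2\operatorname{area}(\Delta)$ and the following holds. For every $t>0$ and every translate $\Delta'$ of $t\Delta$, there are valuations $\val_i$ of these types, at distinct points of $(\C^*)^2$, such that each nonzero $F\in V(\Delta')$ has $\val_i(F)\le t$ for some $i$.
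\end{definition}

For fixed $t$ and $\Delta'$ this is a Zariski open condition on the valuations. The notion is invariant under translations and $GL_2(\Z)$. For $\Delta=T(A,B)$ or $\Delta_e(a,b)$ it suffices to treat $\Delta'=t\Delta$, since the lattice points of any translate lie in a lattice translate. Lemmas \ref{lem:cut} and \ref{lem:zoom} give two rules.
\begin{enumerate}
\item[(F1)] If a line cuts $\Delta$ into two polygons, then lists filling them combine to a list filling $\Delta$.
\item[(F2)] In a list filling $\Delta$, an entry $(W,H)$ may be replaced by a list filling $T(W,H)$.
\end{enumerate}
For (F2), apply Lemma \ref{lem:zoom} to the subspace on which the other valuations exceed $t$.

The method of the next lemma is due to OpenAI \cite{O1,O2,O3}; compare \cite[Proposition 8.1]{I} and \cite{T}. We include a proof of the form that we need.

\begin{lemma}\label{lem:triangle}
If $W\ge3A\ge3B>0$ are rational, then $(W,AB/W)$ fills $T(A,B)$.
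\end{lemma}

\begin{proof}
Put $H=AB/W$ and $h=B/3$. Write $W=A_2+nh$ with $n\in\Z$ and $3h\le A_2<4h$, and put $A_1=3A-A_2$. Then $5h<A_1\le nh$, so $1/A_1+1/A_2<1/h$. Let $\omega(i,j)=\max\{i/A_1,-i/A_2\}+j/h$.

Choose coordinates $u,v$ at the origin with $uv=x^2-y^2-y^3$. Let $e_i=u^i$ for $i\ge0$ and $e_i=v^{-i}$ for $i<0$. Expand $0\ne F\in V(tT(A,B))$ as $\sum c_{ij}e_i(uv)^j$. We first show that
\begin{equation}\label{eq:node}
c_{ij}\ne0\ \text{ for some $(i,j)$ with }\omega(i,j)\le t .
\end{equation}
Write $F=(uv)^jF_1$ with $j$ maximal. For the grading $\deg x=1/A$, $\deg y=1/B$, the cubic has degree $1/h$, so $\deg F_1\le t-j/h$. The parametrization $x=\zeta(\zeta^2-1)$, $y=\zeta^2-1$ of the cubic turns $F_1$ into a nonzero polynomial in $\zeta$ of degree at most $3A(t-j/h)$. Hence $F_1$ has order at most $A_1(t-j/h)$ on the branch $v=0$, or order at most $A_2(t-j/h)$ on the branch $u=0$. This is \eqref{eq:node}.

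For small $\tau>0$ put $\eta=\tau^{1/A_1+1/A_2}$, and define coordinates $z,w$ by
\[
u=\tau^{1/A_1}z,\qquad uv=\eta+\tau^{1/h}z^nw .
\]
Let $\val$ be the valuation of type $(W,H)$ in the coordinates $z-1,w-1$. Suppose that, along a sequence $\tau\to0$, there are nonzero $F_\tau\in V(tT(A,B))$ with $\val(F_\tau)>t$. We may assume $F_\tau\to F\ne0$. Write $F_\tau=\sum c_{ij}(\tau)e_i(uv-\eta)^j$. Then $c_{ij}(\tau)\to c_{ij}$, and Cauchy's estimates give $|c_{ij}(\tau)|\le C^{1+|i|+j}$. Near $(z,w)=(1,1)$ we have
\[
e_i(uv-\eta)^j=\tau^{\omega(i,j)}z^{i+nj}w^j(1+o(1))^{\max\{0,-i\}} .
\]
Divide $F_\tau$ by the largest of the numbers $|c_{ij}(\tau)|\tau^{\omega(i,j)}$ with $\omega(i,j)\le t$. By \eqref{eq:node}, the terms with $\omega>t$ tend to zero. So a subsequence converges to a nonzero Laurent polynomial $G(z,w)$ with $\val(G)>t$. Its exponents lie in $tT'$, where $T'$ has vertices $(-A_2,0)$, $(A_1,0)$, $(nh,h)$.

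The triangle $T'$ has width $W$ and area $AB/2$, so its longest vertical chord has length $H$. Write $G=(w-1)^kG_1$ with $k$ maximal. If $z^i$ occurs in $G_1$, then the vertical chord of $tT'$ over $i$ has length at least $k$. Such $i$ lie in an interval of length $W(t-k/H)$. So $G_1(z,1)$ has order at most $W(t-k/H)$ at $z=1$. This gives $\val(G)\le t$, a contradiction.
\end{proof}

The following variant of a classical argument on semistable ruled surfaces lets us avoid thin triangles when a polygon has a short side.

\begin{lemma}\label{lem:trapezoid}
If $0\le a\le b$ are rational and $b>0$, then four copies of $\big(b,(2a+b)/4\big)$ fill $\Delta_1(a,b)$.
\end{lemma}

\begin{proof}
Put $\kappa=(2a+b)/4b$, so that $1/4\le\kappa\le3/4$. Take four general points $(x_i,y_i)$. Let $o_i$ be the monomial valuation with $o_i(x-x_i)=1$ and $o_i(y-y_i)=\kappa$. Then $o_i/\kappa b$ has the required type. It suffices to prove that
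\begin{equation}\label{eq:disc}
\sum o_i(F)\le d+(2\kappa-\tfrac12)n
\end{equation}
for every polynomial $F$ of degree $d$ and $y$-degree $n$, because the right side is at most $4t\kappa b$ on $V(t\Delta_1(a,b))$. Both sides are additive in products, so let $F$ be irreducible.

The case $n=0$ is clear. If $n=1$, then $o_i(F)\le\kappa$ for each $i$. The left side of \eqref{eq:disc} is then at most $2\kappa$ if $d=1$, and at most $4\kappa$ if $d\ge2$, which suffices.

If $n\ge2$, the discriminant of $F$ in $y$ is nonzero. It is homogeneous of degree $2n-2$ and isobaric of weight $n(n-1)$ in the coefficients, and it is unchanged by translating $y$. So its degree is at most $(2n-2)d-n(n-1)$, and its order at $x_i$ is at least $(2n-2)o_i(F)-\kappa n(n-1)$. Comparing these gives \eqref{eq:disc}.
\end{proof}

\begin{proposition}\label{prop:vanishing}
Let $N$ be a nef and big divisor on a smooth projective toric surface $S$, whose polygon is filled by the types $(W_i,H_i)$. Very general valuations of these types have the following properties.
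\begin{enumerate}
\item[$(i)$] $N\cdot\Gamma\ge\sum W_iH_i\val_i(\Gamma)$ for every effective divisor $\Gamma$.
\item[$(ii)$] The union of the schemes with ideals $\{\val_i\ge1-1/W_i-1/H_i\}$ imposes independent conditions on $H^0(K_S+N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi$ be the weighted blow-up extracting the valuations. Scale its exceptional curves to $\mathbb Q$-divisors $E_i$ so that the strict transform of $\Gamma$ is $\pi^*\Gamma-\sum\val_i(\Gamma)E_i$. Then $E_i^2=-W_iH_i$. The class $\tilde N=\pi^*N-\sum E_i$ has square zero and meets $\pi^*N$ positively, so it is pseudoeffective. It is not big, since otherwise some section of a multiple $tN$ would have $\val_i>t$ for all $i$. In its Zariski decomposition on a resolution, the positive part therefore has square zero. So does the negative part, which must then vanish. Thus $\tilde N$ is nef, and $(i)$ follows.

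For small rational $\epsilon>0$, the class $\pi^*N-(1-\epsilon)\sum E_i$ is nef and big. Kawamata--Viehweg vanishing \cite[Chapter 9]{La} gives $H^1(\mathcal O_S(K_S+N)\otimes\mathcal J)=0$ for the associated multiplier ideal $\mathcal J$. By Howald's formula \cite{Ho}, $\mathcal J$ is generated at the $i$th point by the $u^\alpha v^\beta$ with $(\alpha+1)/W_i+(\beta+1)/H_i>1-\epsilon$. This gives $(ii)$.
\end{proof}

\section{Exact interpolation along a curve}

In this section all fat points have multiplicity $m$, and we put
\[
M=m+1,\qquad \nu=1200 .
\]
We use collisions of fat points, in the spirit of \cite{Ev,R}, and degeneration to the normal cone of a curve, as in \cite{CM1,CM2}. The collision we need has two arms whose lengths depend on a real parameter. The \emph{standard monomials} of a monomial scheme are those outside its ideal.

\begin{lemma}\label{lem:hook}
Let $\lambda,\lambda'>0$ be irrational, with $n=\lambda+\lambda'\in\Z$ and $1/\lambda+1/\lambda'\le1$. Then
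\[
(uv)^ku^i\quad(0\le i<\lambda(m-k)),\qquad (uv)^kv^i\quad(0\le i<\lambda'(m-k)),
\]
for $0\le k<m$, are the standard monomials of a flat limit of $n$ fat points.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of $n$ fat points on the curve $uv=1$. The grading $\deg u=1/\lambda$, $\deg v=1/\lambda'$ orders the monomials totally, and the ideal of leading terms of $I$ is a flat limit. For an integer $j\ge1$, the interval $(-\lambda'j,\lambda j)$ contains exactly $nj$ integers. So the list has $n\binom M2$ distinct members, and it suffices to show that none is the leading monomial of an $F\in I$.

Suppose that a member with index $k$ is. Write $F=(uv-1)^lG$ with $l$ maximal. Then $l\le k$, and $\deg G<(k-l)\deg(uv)+m-k\le m-l$. Thus $G(u,1/u)$ is a nonzero Laurent polynomial whose exponents lie among $n(m-l)$ consecutive integers. But it has $n(m-l)$ zeros in $\C^*$, counted with multiplicity, which is impossible.
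\end{proof}

A \emph{slope} is a number $\gamma\in\frac1M\Z$ with $1/\nu<\gamma<1$. Given a slope, put
\[
\theta=1-\gamma,\qquad c(\gamma)=3M-1+\theta M<4M .
\]
Apply Lemma \ref{lem:hook} with $n=\nu+3$ and $\lambda'=1+\gamma\mp\epsilon$, for a small irrational $\epsilon>0$. We call the two resulting schemes the \emph{pair of hooks} of slope $\gamma$. We place hooks at points of the axis $v=0$ by translating $u$.

For $k<m$, a function $f(u)v^k$ vanishes on the first or second hook exactly when the order of $f$ at its support is at least
\begin{equation}\label{eq:rows}
M+\nu(m-k)+\lfloor\theta(m-k)\rfloor
\quad\text{or}\quad
m+\nu(m-k)+\lceil\theta(m-k)\rceil ,
\end{equation}
respectively. The \emph{arm} of a hook with ideal $I$ is the scheme with ideal $I:v^m$. The standard monomials of the two arms are the $u^iv^j$ with $i<m$ and
\begin{equation}\label{eq:arms}
j<\gamma(m-i),\qquad\text{respectively}\qquad j\le\gamma(m-i).
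\end{equation}
Their total length is $\sum_{t=1}^m(\lceil\gamma t\rceil+\lfloor\gamma t\rfloor+1)$. Pairing $t$ with $M-t$, we find that it equals
\begin{equation}\label{eq:length}
m(\gamma M+1)=8\binom M2-m\,c(\gamma).
\end{equation}

The rounding errors in \eqref{eq:rows} cancel if the order of the powers of $v$ is reversed at one of the two hooks. Two more fat points, acting as elementary transformations, produce this reversal.

\begin{lemma}\label{lem:flip}
\begin{enumerate}
\item[$(i)$] Two general fat points kill the polynomials of bidegree at most $(m,m-1)$, and also those of bidegree at most $(m-1,m)$.
\item[$(ii)$] A pair of hooks of slope $\gamma$ at distinct points of $v=0$, together with two suitable fat points, kills the space of polynomials $F=\sum_{k<m}f_k(u)v^k$ with $\deg f_k<c(\gamma)+2\nu(m-k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, move the points to $(0,0)$ and $(\infty,\infty)$ in $\popo$. No monomial vanishes to order $m$ at both.

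For $(ii)$, let the hooks lie at $u=\xi_1,\xi_2$, and put $g=(u-\xi_1)^\nu(u-\xi_2)^\nu$. If $F$ vanishes on them, then by \eqref{eq:rows}
\[
F=(u-\xi_1)^M(u-\xi_2)^mg^m\,G(u,v/g),
\]
where $G$ is a polynomial of degree at most $m+\theta M$ in $u$. Make a general projective change of $u$ that sends $\xi_1,\xi_2$ to $0,\infty$. By \eqref{eq:rows}, the monomials $u^iv^k$ of $G$ now satisfy
\begin{equation}\label{eq:strip}
i+\theta k>\theta m-1,\qquad i-\theta k\le m+\theta .
\end{equation}
Put the two fat points at $(1,1)$ and $(-1,-1)$ in the coordinates of $G$.

The forms $v-u$ and $1-uv$ are linear in $v$, with determinant $1-u^2$. Over the local ring of the $u$-line at $\pm1$, they span the same module as $u\mp1$ and $v\mp1$. Since $G$ has $v$-degree less than $m$ and multiplicity at least $m$ at both points, it follows that
\[
G=(1-u^2)\sum_{k<m}g_k(u)(v-u)^k(1-uv)^{m-1-k}
\]
with polynomials $g_k$.

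Give $u,v$ weights $1,\theta$. The lowest terms of $v-u$ and $1-uv$ are $v$ and $1$, so the lowest terms of the summands cannot cancel. Thus \eqref{eq:strip} gives $\ord_0g_k>\theta(m-k)-1$. Next give $u,v$ weights $1,-\theta$. The highest terms are $-u$ and $-uv$, and again nothing cancels. Thus
\[
2+\deg g_k+k+(m-1-k)(1-\theta)\le m+\theta,
\]
that is, $\deg g_k\le\theta(m-k)-1$. Hence every $g_k$ is zero.
\end{proof}

Let $D\subset S_e$ be a smooth irreducible curve with $D^2>0$, and let $L''$ be a nef class. Put
\[
L'=L''+D,\qquad L=L'+mD,\qquad \sigma=h^0(L')-h^0(L''),\qquad \chi=h^0(L)-s\binom M2 .
\]
Let $Z_0$ be a union of $n$ fat points off $D$. On a small polydisc missing $Z_0$, trivialize $L$ and choose coordinates $u,v$ with $D=\{v=0\}$. Fix slopes $\gamma_1,\dots,\gamma_p$, where $p\ge0$. Place the corresponding $2p$ hooks at distinct points $\xi=(\xi_1,\dots,\xi_{2p})$ of the disc $v=0$. Let $Y_\xi$ be the union of $Z_0$ and their arms, and put $w=h^0(L')-\deg Y_\xi$.

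\begin{proposition}\label{prop:absorb}
Suppose that $\chi<\binom M2$ and that the following hold.
\begin{enumerate}
\item[(a)] For a dense set of $\xi$, the scheme $Y_\xi$ imposes independent conditions on $H^0(L')$, and no nonzero section of $L'$ vanishes on both $Y_\xi$ and $D$.
\item[(b)] $s\equiv n+D^2\pmod2$, $\ D^2\ge2p\nu$, and $\sigma\ge4pM+w+\max\{0,-\chi\}$.
\end{enumerate}
Then the sections of $L$ vanishing on $s$ general fat points form a space of dimension $\max\{0,\chi\}$.
\end{proposition}

\begin{proof}
It suffices to find one configuration for which the dimension is at most $\max\{0,\chi\}$. Define integers
\[
\rho=\sigma-\sum c(\gamma_i),\qquad J=\tfrac12(s-n-8p-D^2),\qquad r=JM-\rho .
\]
For $0\le k<m$, let $B_k$ be the restriction of $H^0(L-kD)$ to $D$, viewed as a space of functions of $u$. By Riemann--Roch, $\dim B_k=\sigma+(m-k)D^2$. So $h^0(L)=h^0(L')+m\sigma+\binom M2D^2$, and \eqref{eq:length} gives
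\begin{equation}\label{eq:chi}
\chi=w-rm .
\end{equation}
We have $w\ge0$ by (a), and then $\rho\ge\max\{0,rm\}$ by (b). Also $r>-M$, because $\chi<\binom M2$. From $JM=r+\rho$ we get $J\ge0$ and $J\ge r$. Write $r_\pm=\max\{0,\pm r\}$.

\smallskip\noindent{\it Step 1: the first $m$ powers of $v$.}
Let $\mathcal B$ be the space of sums $\sum_{k<m}f_kv^k$ with $f_k\in B_k$. At general points of the disc, impose the following conditions for all $k$:
\begin{enumerate}
\item[1.] $\ord f_k\ge c(\gamma_i)+2\nu(m-k)$, at one point for each $i=1,\dots,p$;
\item[2.] $\ord f_k\ge m-k$, at $D^2-2p\nu$ points;
\item[3.] $\ord f_k\ge M$, at $J-r_+$ points;
\item[4.] $\ord f_k\ge r_+m+r_-$, at one point $\xi_0$.
\end{enumerate}
For each $k$ these orders add up to $\dim B_k$. By the Wronskian argument, only $0\in\mathcal B$ satisfies them all.

A condition of the second kind is a fat point on $v=0$. We replace those of the first and third kinds one at a time, applying Lemma \ref{lem:zoom} to the subspace defined by all the other conditions. With weights $(1,2\nu)$ and Lemma \ref{lem:flip}$(ii)$, a condition of the first kind is replaced by a pair of hooks and two fat points. With weights $(1,0)$ and Lemma \ref{lem:flip}$(i)$, a condition of the third kind is replaced by two fat points.

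We obtain positions $\xi$ for the hooks, and a union $Z_1$ of $2p+D^2-2p\nu+2(J-r_+)$ fat points disjoint from them, such that
\begin{itemize}
\item[$(*)$] no nonzero element of $\mathcal B$ that is divisible by $(u-\xi_0)^{r_+m+r_-}$ vanishes on the hooks and on $Z_1$.
\end{itemize}
This persists when $\xi$ and $\xi_0$ move slightly, so we may assume that $\xi$ satisfies (a).

\smallskip\noindent{\it Step 2: the power $v^m$.}
Let $U$ be the space of sections of $L$ vanishing on $Z_0$ and on the hooks. Let $\operatorname{gr}U=\bigoplus U_kv^k$ be the span of their lowest terms in $v$. The ideals of the hooks are homogeneous in $v$, so $\operatorname{gr}U$ vanishes on the hooks. For $k<m$ we have $U_k\subseteq B_k$. The elements of $U$ vanishing on $mD$ correspond to the sections of $L'$ vanishing on $Y_\xi$. So (a) gives $\dim U_m=w$ and $U_k=0$ for $k>m$. Move $\xi_0$ off the zeros of the Wronskian of $U_m$.

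Let $G\subseteq\operatorname{gr}U$ be the subspace vanishing on $Z_1$. Let $G_0\subseteq G$ consist of the elements divisible by $(u-\xi_0)^{r_+m}$. The projection $G_0\to U_m$ has image of dimension at most $\max\{0,w-r_+m\}$. By $(*)$, its kernel has dimension at most $mr_-$. Hence $\dim G_0\le\max\{0,\chi\}$ by \eqref{eq:chi}.

By Lemmas \ref{lem:flip}$(i)$ and \ref{lem:cut}, some $2r_+$ fat points kill the polynomials with $u$-degree less than $r_+m$ and $v$-degree at most $m$. Lemma \ref{lem:zoom}, applied at $\xi_0$ with weights $(1,0)$, gives a union $Z_2$ of $2r_+$ fat points that kills a complement of $G_0$ in $G$. So the subspace of $\operatorname{gr}U$ vanishing on $Z_1\cup Z_2$ has dimension at most $\max\{0,\chi\}$.

\smallskip\noindent{\it Step 3: return to the surface.}
Under the substitution $v\mapsto\tau v$, the space $U$ tends to $\operatorname{gr}U$ as $\tau\to0$. So, for small $\tau$, the same bound holds for the subspace of $U$ vanishing on the image of $Z_1\cup Z_2$ under $(u,v)\mapsto(u,\tau v)$. Finally, deform each hook to $\nu+3$ fat points. The total number of fat points is
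\[
n+2p(\nu+3)+2p+(D^2-2p\nu)+2J=s .\qedhere
\]
\end{proof}

\section{The regularity of general fat points}

\begin{theorem}\label{thm:main}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$, $m\ge1$ and $e\in\{0,1\}$. Let $L=(a,b)$ be a class on $S_e$ with $b\ge2m$, where $a\ge2m$ if $e=0$ and $a\ge0$ if $e=1$. Then $s$ general points of multiplicity $m$ impose exactly
\[
\min\Big\{h^0(L),\ s\binom{m+1}2\Big\}
\]
conditions on $H^0(L)$.
\end{theorem}

We keep the notation $M=m+1$ and $\nu=1200$. One more lemma is needed.

\begin{lemma}\label{lem:polygon}
Let $m\ge600$ and $W=m+600$. Let $A\ge0$ and $B\ge M$ be integers. Assume that $A\ge2M$, or that $e=1$ and $B\ge2M$. Let $\Delta$ be $\Delta_e(A,B)$, with or without the corner $i+j<M$ removed. Then $\Delta$ is filled by two copies of a list $(W,\gamma_1^*W),\dots,(W,\gamma_p^*W)$ with $1/576\le\gamma_i^*\le1/9$.
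\end{lemma}

\begin{proof}
Suppose that the corner is removed. If $A\ge2M$, the line $i=M$ cuts $\Delta$ into pieces equivalent to $\Delta_1(B-M,M)$ and $\Delta_e(A-M,B)$. Otherwise the line $j=M$ cuts it into pieces equivalent to $\Delta_0(A+B-M,M)$ and $\Delta_1(A,B-M)$. Also, $\Delta_1(\alpha,\beta)$ can be cut into $\Delta_0(\alpha,\beta)$ and $\Delta_1(0,\beta)$. By (F1), it therefore suffices to treat rectangles with both sides at least $M$, and trapezoids $\Delta_1(\alpha,\beta)$ with $\alpha\le\beta$ and $\beta\ge M$.

Cut a rectangle into equal rectangles with sides in $[m/6,m/3]$, and halve each along a diagonal. For a trapezoid, Lemma \ref{lem:trapezoid} and (F2) reduce us to four equal right triangles whose legs have ratio at most $4$. Cut each of these, by lines parallel to its sides, into congruent similar triangles with longer leg in $[m/6,m/3]$.

In both cases the triangles occur in equal pairs. Their legs are at most $m/3$, and the product of the legs lies in $[m^2/144,m^2/9]$. Since $m\le W\le2m$, Lemma \ref{lem:triangle} gives the result.
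\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
All implied constants below are absolute. If $e=0$, assume $a\ge b$. Put $\chi=h^0(L)-s\binom M2$. If $\chi\ge0$, we may add points until $0\le\chi<\binom M2$. If $\chi<0$, we may increase $a$ until $-b\le\chi\le0$, at which stage $2h^0(L)\ge s\binom M2$. We may then remove points until $-\binom M2<\chi\le0$. So it suffices to prove the conclusion when
\[
|\chi|<\binom M2,\qquad \chi\ge-b,\qquad h^0(L)\ge s_0M^2/8 .
\]

Put $q_1=\max\{0,\lfloor a/M\rfloor-2\}$, $q_2=\max\{1,\lfloor b/M\rfloor-2\}$ and $q=q_1+q_2$. Since $h^0(L)=O(M^2q^2)$, we can make $q$ as large as we wish by the choice of $s_0$. In particular $q_1\ge q_2$ if $e=0$. Let $D$ be a very general curve of class $(q_1,q_2)$. It is smooth and irreducible.

Put $L''=L-MD=(a'',b'')$ and $L'=L''+D$. Then $0\le a''<3M$ and $m-1\le b''<4M$. Moreover $a''\ge2M$ if $q_1\ge1$, and $b''\ge2M$ if $q_2\ge2$. By Riemann--Roch, $\sigma=L''\cdot D+(D^2-K\cdot D)/2$. It follows that
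\begin{equation}\label{eq:sigma}
D^2\ge q,\qquad mq\le\sigma=O(mD^2),\qquad b\le\sigma/2+5M .
\end{equation}
For the last inequality, note that $b=Mq_2+b''$, and that $L''\cdot D\ge2Mq_2$ if $q_2\ge2$.

We verify the hypotheses of Proposition \ref{prop:absorb}. Case 1 determines an absolute constant $m_0$, and $s_0$ is then chosen large enough for both cases.

\smallskip\noindent{\it Case 1: $m\ge m_0$.}
Put $\epsilon=1/m+1/q$, which we may assume to be as small as we wish. Choose $n\in\{0,1\}$ with $s\equiv n+D^2\pmod 2$. If $n=0$, let $S=S_e$. If $n=1$, let $Z_0$ be the fat point at $x=y=0$, and let $S$ be the blow-up of that point, with exceptional curve $E$. Clearly $Z_0$ imposes independent conditions on $H^0(L')$. Put
\[
N=L'-nmE-K_S .
\]
This class is nef and big. Its polygon is as in Lemma \ref{lem:polygon}, with $(A,B)=L'-K$. Take $W$ and $\gamma_1^*,\dots,\gamma_p^*$ from that lemma, so that $N^2=2\sum\gamma_i^*W^2$. Let $\gamma_i$ be the largest element of $\frac1M\Z$ not exceeding $\gamma_i^*$. It is a slope once $m\ge1152$.

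We have $N\cdot D\ge\sigma$ and $N^2\le(D+L''-K)^2\le4\sigma+O(m^2)$. Also $p=O(N^2/m^2)$. With \eqref{eq:sigma}, this gives
\begin{equation}\label{eq:small}
N^2=O(\epsilon m\sigma),\qquad pM=O(\epsilon\sigma),\qquad p=O(\epsilon D^2).
\end{equation}
In particular $D^2\ge2p\nu$.

At the support $\xi_j$ of a hook of slope $\gamma_i$, take the valuation of type $(W,\gamma_i^*W)$ in the coordinates $u-\xi_j,v$. It depends only on the subscheme of $D$ of length $600$ at $\xi_j$. We claim that these valuations are very general when $\xi$ is. We have $\dim|D|\ge D^2/2\ge1200p$. By the Wronskian argument, the $2p$ subschemes impose $1200p$ independent conditions on $|D|$ when their supports are general on $D$. As the curve and its $2p$ points vary, the subschemes therefore move in a family of dimension $2p+1200p=2p\cdot601$. This is the dimension of the irreducible variety of all such tuples of curvilinear schemes, which proves the claim. So Proposition \ref{prop:vanishing} applies for a dense set of $\xi$.

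By \eqref{eq:arms}, a standard monomial $u^\alpha v^\beta$ of an arm of slope $\gamma_i$ satisfies
\[
(\alpha+1)+(\beta+1)/\gamma_i^*\le m+577<W .
\]
So the arms lie in the schemes of Proposition \ref{prop:vanishing}$(ii)$. Hence $Y_\xi$ imposes independent conditions on $H^0(L')$.

Suppose that a nonzero section of $L'$ vanishes on $Y_\xi$ and on $D$. By \eqref{eq:arms}, its valuation at an arm of slope $\gamma_i$ is at least $(\gamma_i/\gamma_i^*)(m/W)=1-O(1/m)$. The valuation of $D$ there is $1/(\gamma_i^*W)=O(1/m)$. Removing $D+nmE$ from the divisor of the section leaves an effective divisor $\Gamma$ of class $N+K_S-D$, all of whose valuations are at least $1-O(1/m)$. Since $-K_S$ is effective, Proposition \ref{prop:vanishing}$(i)$ gives
\[
N^2-\sigma\ge N\cdot\Gamma\ge N^2-O(N^2/m).
\]
By \eqref{eq:small} this says $\sigma=O(\epsilon\sigma)$, which is false for small $\epsilon$. Thus (a) holds.

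By Pick's formula, $h^0(K_S+N)\le N^2/2=\sum\gamma_i^*W^2$. By \eqref{eq:length}, the $i$th pair of arms has length at least $\gamma_i^*m^2$. So $w=O(pM)$. Now \eqref{eq:sigma} and \eqref{eq:small} give
\[
4pM+w+\max\{0,-\chi\}\le\sigma/2+O(\epsilon\sigma)\le\sigma ,
\]
and (b) holds.

\smallskip\noindent{\it Case 2: $m<m_0$.}
Take $p=0$. Choose $n\in\{h^0(L'')+1,h^0(L'')+2\}$ with $s\equiv n+D^2\pmod2$. Let $Z_0$ consist of $n$ general fat points, so that it kills $H^0(L'')$. The number $n$ is bounded in terms of $m_0$. So for large $q$ the space $H^0(L')$ contains all $x^iy^j$ with $i<nm$ and $j<m$. By the Chinese remainder theorem, $Z_0$ imposes independent conditions on it, and (a) holds. Finally,
\[
\sigma-w=n\binom M2-h^0(L'')\ge\binom M2>|\chi| ,
\]
so (b) holds.
\end{proof}

We take $s_0\ge10$ from now on.

\begin{corollary}\label{cor:plane}
For $s\ge s_0$, $m\ge1$ and $d\ge0$, the forms of degree $d$ on $\pr^2$ vanishing to order $m$ at $s$ general points form a space of dimension $\max\{0,\binom{d+2}2-s\binom{m+1}2\}$.
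\end{corollary}

\begin{proof}
For $d\ge2m$, apply Theorem \ref{thm:main} to the class $(0,d)$ on $S_1$. The space is zero for $d=2m$, and hence also for $d<2m$.
\end{proof}

It remains to treat the bidegrees with $\min\{a,b\}<2m$. We use the classical elementary transformations (cf.\ \cite{DR}). Fix $s$, and let $h_e(a,b;m)$ be the dimension of the space of sections of $(a,b)$ on $S_e$ vanishing to order $m$ at $s$ general points. For $b\ge0$ we have
\begin{align}
h_0(a,b;m)&=h_0(a-s(m-b),\,b;\,b)&&\text{if }b<m,\label{eq:r1}\\
h_0(a,b;m)&=h_e(a-sm+\lfloor s/2\rfloor b,\,b;\,b-m)&&\text{if }b\ge m,\ e\equiv s\ (\mathrm{mod}\ 2).\label{eq:r2}
\end{align}
For \eqref{eq:r1}, divide by the factors $(x-x_i)^{m-b}$. For \eqref{eq:r2}, blow up the points and contract the fibers $x=x_i$. At general points each such step exchanges $S_0$ and $S_1$. So a general configuration on either side gives some configuration on the other, and semicontinuity in both directions gives equality. Note also that for $a<0$ we have $h_0(a,b;m)=0$ and $h_1(a,b;m)=h_1(0,a+b;m)$.

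\begin{corollary}\label{cor:all}
Let $Z\subset\popo$ be a union of $s\ge s_0$ general points of multiplicity $m$. Every value $\HH_Z(a,b)=(a+1)(b+1)-h_0(a,b;m)$ is computed in finitely many steps by Theorem \ref{thm:main}, Corollary \ref{cor:plane}, \eqref{eq:r1} and \eqref{eq:r2}. If $s=2k+1$, then $\reg_B(Z)$ is exactly the set of $(a,b)$ with
\[
a,b\ge m-1,\qquad (a+1)(b+1)\ge s\binom{m+1}2,\qquad \min\{a+kb,\ ka+b\}\ge sm-1 .
\]
\end{corollary}

\begin{proof}
By symmetry, assume $a\ge b$. If $b\ge2m$, the theorem applies. If $b<m$, then \eqref{eq:r1} and \eqref{eq:r2} reduce the multiplicity to zero. If $m\le b<2m$, then \eqref{eq:r2} replaces $m$ by $m'=b-m<m$. For even $s$ we are again on $S_0$, and we repeat. For odd $s$ we are on $S_1$ with $b\ge2m'$, where Theorem \ref{thm:main} or Corollary \ref{cor:plane} applies.

Let $s=2k+1$. The first condition is necessary, as one sees by restricting to the two rulings through a point of $Z$. The second is a dimension count. The third follows by restricting to the smooth rational curves of classes $(k,1)$ and $(1,k)$ through the $s$ points.

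Conversely, suppose that the conditions hold and $a\ge b$. We may assume $m-1\le b<2m$. The reduction leads to the class $(a',b)$ on $S_1$, with $a'=a+kb-sm\ge-1$ and multiplicity $m'=\max\{0,b-m\}$. A direct calculation gives
\[
(a'+1)(b+1)+\binom{b+1}2-s\binom{m'+1}2=(a+1)(b+1)-s\binom{m+1}2\ge0 .
\]
The left side equals $h_1(a',b;m')$. This is trivial if $m'=0$. Otherwise it follows from Theorem \ref{thm:main} if $a'\ge0$, and from Corollary \ref{cor:plane} with $d=b-1$ if $a'=-1$. Hence $\HH_Z(a,b)=\deg Z$.
\end{proof}

\end{document}
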